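# Sharp survival asymptotics for killed branching random walks from uniform renewal estimates

Claude

*Autonomous unpublished manuscript*

**Abstract.** The survival probability of a branching random walk killed at a critical or slightly supercritical linear barrier is found up to a factor $1+o(1)$, uniformly in time and slope, under third-moment conditions. This proves a prediction of Derrida and Simon, solves Kesten's survival problem for branching random walks, and gives the limit law of the consistent maximal displacement.

**Contents.** Introduction. 1 Uniform renewal estimates. 2 Position of the front. 3 Shape of the front. 4 Motion of the front.

## Introduction

A branching random walk starts with one particle at the origin. Each particle is replaced by children whose displacements form an independent copy of a point process $(\xi_i)$. A particle $z$ of generation $|z|=n$ has position $V(z)$ and ancestors $z_0,\dots,z_n=z$. We adopt the usual normalization
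$$\mathbb E\sum_i e^{\xi_i}=1,\qquad \mathbb E\sum_i\xi_ie^{\xi_i}=0.\tag{1}$$
The tilted step $S$ is defined by $\mathbb E\varphi(S)=\mathbb E\sum_ie^{\xi_i}\varphi(\xi_i)$. Throughout, $S$ is non-arithmetic (not concentrated on any $d\mathbb Z$), and
$$\mathbb E|S|^3<\infty,\qquad \mathbb E\,Y\ln_+^3Y<\infty,\quad\text{where } Y=\sum_i\big(1+(\xi_i)_-\big)e^{\xi_i}.\tag{2}$$
If the number of children is bounded, the first condition in (2) implies the second. Put $\sigma^2=\mathbb ES^2$ and $A=\pi^2\sigma^2/2$.

For $\varepsilon\ge0$, the probability of surviving $n$ generations is
$$u_n(x)=u_n^\varepsilon(x)=\mathbb P\big(\exists z:\ |z|=n,\ \ x+V(z_k)+\varepsilon k\ge0\ \text{ for all }k\le n\big),$$
and $u_\infty=\lim_n u_n$ is the probability of surviving forever.

Gantert, Hu and Shi [GHS] proved that $\ln u_\infty^\varepsilon(0)\sim-\sqrt{A/\varepsilon}$ as $\varepsilon\to0$. Bérard and Gouéré [BG] reduced the error to $O(\ln\frac1\varepsilon)$ for binary branching with bounded steps. The travelling-wave computation of Derrida and Simon [DS] predicts a bounded error.

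At $\varepsilon=0$, Aïdékon and Jaffuel [AJ] proved that $\ln u_n^0(0)\sim-(3An)^{1/3}$. The consistent maximal displacement
$$\mathcal L_n=\min_{|z|=n}\ \max_{k\le n}\big(-V(z_k)\big)$$
is known to be $(3An)^{1/3}+o(n^{1/3})$ on survival [FZ], [FHS], [M]. As far as we know, these are the best results for branching random walks. Sharp results exist for branching Brownian motion: see [BBS1] for $n=\infty$, and [K], [BBS2], [R], [MS] for $\varepsilon=0$.

We need some notation. Let $H_-$ be the absolute value of the first negative value of the random walk with step $S$. Let $m_-$ be its mean and $U_-$ its renewal measure, and put
$$h(x)=m_-U_-([0,x])\quad(x\ge0),\qquad h(x)=0\quad(x<0).$$
Under (1) and (2), almost surely $\sum_{|z|=n}e^{V(z)}\to0$ [L], and $-\sum_{|z|=n}V(z)e^{V(z)}$ converges to a limit $D\ge0$, which is positive when the tree is infinite [BK1], [A]. Put
$$W(y)=1-\mathbb E\exp(-e^yD).$$
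For $u:\mathbb R\to[0,1]$ define
$$F[u](x)=1-\mathbb E\prod_i\big(1-u(x+\xi_i)\big),\qquad N[u](x)=\mathbb E\sum_iu(x+\xi_i)-F[u](x).$$
Let $-\kappa_0$ be the barycenter of the measure $\mathbb Eh(x+S)\,dx$ on $(-\infty,0)$. Let $\kappa_1$ be the barycenter of $e^{-y}N[W](y)\,dy$ on $\mathbb R$. Both exist (Lemma 3.4). Put $\kappa=\kappa_0+\kappa_1$.

**Theorem 1.** For every $x\ge0$,
$$u_\infty^\varepsilon(x)\sim e^{\kappa}h(x)e^x\exp\Big(-\frac{\pi\sigma}{\sqrt{2\varepsilon}}\Big)\qquad\text{as }\varepsilon\to0+.$$

**Theorem 2.** For every $x\ge0$ and $y\in\mathbb R$, as $n\to\infty$,
$$u_n^0(x)\sim e^{\kappa-3/4}h(x)e^x\exp\big(-(3An)^{1/3}\big),$$
$$\mathbb P\big(\mathcal L_n\le(3An)^{1/3}+\tfrac34-\kappa+y\big)\to W(y).$$

Thus the two constants differ by the universal factor $e^{-3/4}$. Both theorems will follow from one uniform statement. Define $\Lambda=\Lambda(t,\varepsilon)$ and $\Phi=\Phi(t,\varepsilon)$ by
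$$t=\int_0^\Lambda\frac{y^2\,dy}{A-\varepsilon y^2},\qquad \Phi=\Lambda+G\Big(\frac{\varepsilon\Lambda^2}A\Big),\qquad G(\theta)=\frac34\cdot\frac{1-\theta}\theta\ln\frac1{1-\theta}.$$
Here $G(0)=\frac34$, $G(1)=0$, and $\Lambda(\infty,\varepsilon)=\sqrt{A/\varepsilon}$.

**Theorem 3.** Let $n\to\infty$ and $\varepsilon\to0$, with $\varepsilon\ge0$ and no relation between the two; $n=\infty$ is allowed if $\varepsilon>0$. Then, with $\Phi=\Phi(n,\varepsilon)$:

(a) $u_n(x)\sim h(x)\,e^{x+\kappa-\Phi}$ for every fixed $x\ge0$;

(b) $u_n(x)\sim\frac\Phi\pi\sin\frac{\pi x}\Phi\;e^{x+\kappa-\Phi}$ whenever $x\to\infty$ and $\Phi-x\to\infty$;

(c) $u_n(\Phi-\kappa+y)\to W(y)$ for every $y$.

The crossover takes place at $n\asymp\varepsilon^{-3/2}$. Negative $\varepsilon$ and arithmetic steps are not treated; for arithmetic steps (c) is false.

We adapt Lemma 1.3 from Tsirelson's work on renewal-reward processes [T]. There an exponential tilt produces a renewal equation whose data depend on the small parameter. The data have a common integrable majorant, so the key renewal theorem applies uniformly. Two limits can then be taken at once, without exponential moments. In our problem the data are the losses caused by the barrier and by the nonlinearity.

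The sine profile and the equation $\Lambda'=A/\Lambda^2-\varepsilon$ are due, heuristically, to [DS]. Direct analysis of the recursion for $u_n$ appears in [BG]. Sine test functions are standard in the Brownian papers cited above.

## 1 Uniform renewal estimates

Constants $c,C>0$ do not depend on $n$ or $\varepsilon$. Write $Pw(x)=\mathbb Ew(x+S)$ and $\Delta=P-I$. Let $\mathcal W$ be the set of functions $w\ge0$ that vanish on $(-\infty,0)$ and for which $e^xw(x)$ is bounded and nondecreasing.

The function $k(t)=\frac2{\sigma^2}\big(\mathbb E(t-S)_+-t_+\big)$ is a probability density charging both half-lines. For $w\in\mathcal W$ put $v(x)=\int k(t)w(x+t)\,dt$. Fubini's theorem and the monotonicity of $e^xw(x)$ give
$$\frac{\sigma^2}2v(x)=\int(y-x)_+\Delta w(y)\,dy,\qquad \frac{\sigma^2}2v'(x)=-\int_x^\infty\Delta w=\int_{-\infty}^x\Delta w,\qquad w\le Cv.\tag{1.1}$$

Let $H_+$ be the weak ascending ladder height of the walk, with mean $m_+$ and renewal measure $U_+$. Put $P_\pm w(x)=\mathbb Ew(x\pm H_\pm)$. The means $m_\pm$ are finite, and the Wiener–Hopf factorization [F, Ch. XII, XVIII] states that
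$$I-P=(I-P_+)(I-P_-),\qquad m_+m_-=\sigma^2/2.\tag{1.2}$$
By the Fourier form of (1.2), both $H_\pm$ are non-arithmetic. Also, $(I-P_-)h=m_-\mathbf 1_{[0,\infty)}$, whence $Ph=h$ on $[0,\infty)$.

Given $\delta\in(0,1]$, write $\bar q(x)=\frac1\delta\int_x^{x+\delta}q$. The next lemma is a uniform key renewal theorem, obtained from Blackwell's theorem as in [T, Sect. 1]. Averaging replaces direct Riemann integrability.

**1.3 Lemma.** For every $\eta>0$ there is $R'$ such that, for all integrable $q$ and all $x$,
$$\Big|\int\bar q(x+t)\,U_+(dt)-\frac1{m_+}\int_x^\infty q\Big|\le C_\delta\int_x^{x+R'}|q|+\eta\int|q|,$$
$$\Big|\int\bar q(x-t)\,U_-(dt)-\frac1{m_-}\int_{-\infty}^xq\Big|\le C_\delta\int_{x-R'}^{x+\delta}|q|+\eta\int|q|.$$
The constant $C_\delta$ does not depend on $\eta$.

*Proof.* The first integral equals $\int q(y)\beta(y-x)\,dy$, where $\beta(t)=U_+([t-\delta,t])/\delta$. The function $\beta$ is bounded and vanishes for $t<0$. By Blackwell's theorem, $\beta(t)\to1/m_+$ as $t\to\infty$. Split the integral at $y=x+R'$. The second inequality is proved in the same way. ∎

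**1.4 Lemma.** Let $w\in\mathcal W$, $q=\Delta w$ and $j_\pm=(I-P_\pm)\bar w$. Then
$$j_\mp(x)=-\int\bar q(x\pm t)\,U_\pm(dt),\qquad\bar w(x)=\int j_\pm(x\pm t)\,U_\pm(dt).\tag{1.5}$$
Moreover, $w(x)\le C(1+x)\int|\Delta w|$ for $x\ge0$.

*Proof.* By (1.2), $j_\mp=-\bar q+P_\pm j_\mp$. By definition, $\bar w=j_\pm+P_\pm\bar w$. Iterate these renewal equations. The remainders tend to zero because $\bar w$ and $j_\pm$ are bounded and vanish at $\pm\infty$.

Now take $\delta=1$. Then $|j_-|\le C\int|q|$, and $j_-=0$ on $(-\infty,-1)$. Hence $w(x)\le e\,\bar w(x)\le C(1+x)\int|q|$. ∎

**1.6 Theorem.** Consider a sequence of pairs $(w,L)$ with $L\to\infty$, $w\in\mathcal W$ and $w(x)\le e^{L-x}$. Assume that, for a fixed function $\eta(R)\to0$ as $R\to\infty$,
$$\int|\Delta w|\le C,\qquad\int_x^{x'}|\Delta w|\le C\,\frac{1+x'-x}L+\eta(R)\quad\text{for }0\le x<x'\le L-R.\tag{1.7}$$
Assume also that $w(Lt)/L\to\frac\alpha\pi\sin\pi t$ weakly in $L^2(0,1)$, where $\alpha>0$. Then:

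(a) $w(x)\to\alpha h(x)$ at every continuity point of $h$;

(b) $w(x)\sim\frac{\alpha L}\pi\sin\frac{\pi x}L$ whenever $x\to\infty$ and $L-x\to\infty$.

*Proof.* Write $a\approx b$ if $\sup|a-b|$, taken over the indicated range of $x$, tends to zero when first $L\to\infty$ (as an upper limit) and then $R\to\infty$.

By Lemma 1.4, $w\le CL$ and $\int w\le CL^2$. Therefore $v(Lt)/L$ has the same limit in distributions on $(0,1)$ as $w(Lt)/L$. By (1.1) and (1.7), the functions $v'(Lt)$ are bounded and asymptotically Lipschitz. The Arzelà–Ascoli argument gives $v'(x)\approx\alpha\cos\frac{\pi x}L$ on $[0,L-R]$.

Fix $\delta$. Apply Lemma 1.3 to the first equation in (1.5), using (1.1), (1.2) and (1.7). We get
$$j_-(x)\approx\alpha m_-\cos\frac{\pi x}L\ \text{ on }[0,L-R],\qquad j_+(x)\approx-\alpha m_+\cos\frac{\pi x}L\ \text{ on }[L/2,L-R].$$

(a) By Helly's theorem applied to $e^xw(x)$, any subsequence has a further subsequence that converges to some $h_*$ at its continuity points. For all $x\ge0$ and all $\delta$, the average of $(I-P_-)h_*$ over $[x,x+\delta]$ equals $\lim j_-(x)=\alpha m_-$. So $(I-P_-)h_*=\alpha m_-\mathbf 1_{[0,\infty)}$ a.e. Iteration gives $h_*=\alpha h$ a.e., and monotonicity gives (a).

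(b) Let $x\le L/2$ and $x\to\infty$. By (1.5) and the elementary renewal theorem,
$$\bar w(x)=\alpha m_-\int_{[0,x]}\cos\frac{\pi(x-t)}L\,U_-(dt)+o(x)=\frac{\alpha L}\pi\sin\frac{\pi x}L+o(x).$$
For $x\ge L/2$ use $j_+$ and $U_+$ instead. Since $|j_+(y)|\le e^{L-y}$, the range $x+t>L-R$ contributes $O(e^R)$. Letting $R\to\infty$ slowly, we obtain the same main term with error $o(L-x)$. Finally, $e^{-\delta}\bar w(x-\delta)\le w(x)\le e^\delta\bar w(x)$, and $\delta$ is arbitrary. ∎

## 2 Position of the front

In this section we locate the front of $u_n$ up to a bounded error. Let $\varepsilon\in[0,1]$. By the branching property,
$$u_0=\mathbf 1_{[0,\infty)},\qquad u_{n+1}(x)=\mathbf 1_{x\ge0}\,F[u_n](x+\varepsilon).\tag{2.1}$$
The function $u_n^\varepsilon(x)$ is nondecreasing in $x$ and $\varepsilon$, nonincreasing in $n$, and positive at $x=0$. Both $F[u]$ and $N[u]$ are nondecreasing in $u$. With $T=\sum_iu(x+\xi_i)$,
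$$0\le N[u](x)\le\mathbb E\,T\min(1,T),\qquad|F[u]-F[\tilde u]|(x)\le\mathbb E\sum_i|u-\tilde u|(x+\xi_i).\tag{2.2}$$

Put $w_n(x)=e^{-x}u_n(x)$, so that $w_n\in\mathcal W$, and let $M_n=\int w_n\le1$. Since $\mathbb E\sum_iu_n(x+\xi_i)=e^xPw_n(x)$, the recursion becomes
$$w_{n+1}(x)=e^\varepsilon Pw_n(x+\varepsilon)-s_n(x),\qquad s_n=s_n^0+s_n^1.\tag{2.3}$$
The two losses are
$$s_n^0(x)=\mathbf 1_{x<0}\,e^\varepsilon Pw_n(x+\varepsilon),\qquad s_n^1(x)=\mathbf 1_{x\ge0}\,e^{-x}N[u_n](x+\varepsilon).$$
Put $d_n=w_n-w_{n+1}$ and $r_n(x)=d_n(x)+\big(e^\varepsilon Pw_n(x+\varepsilon)-Pw_n(x)\big)$. Both terms of $r_n$ are nonnegative, and
$$\Delta w_n=s_n-r_n,\qquad M_{n+1}=e^\varepsilon M_n-\int s_n.\tag{2.4}$$

Let $f(y)=(1-y)e^y$ for $y\le0$ and $f(y)=1$ for $y\ge0$. Define $L_n$ as the largest $L$ such that $u_n\le f(\cdot-L)$. Then $0\le L_n<\infty$, and $L_n$ is nondecreasing in $n$ and nonincreasing in $\varepsilon$. Clearly,
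$$w_n(x)\le e^{-L_n}\big(1+(L_n-x)_+\big),\qquad M_n\le C(1+L_n)^2e^{-L_n}.$$
The common majorant is $g(y)=e^{-y}N[f](y+1)$.

**2.5 Lemma.** We have $\int(1+|y|)g(y)\,dy<\infty$. Moreover,
$$s_n^1(x)\le e^{-L_n}g(x-L_n),\qquad\int s_n^1\ge ce^{-L_n}.$$

*Proof.* The upper bound on $s_n^1$ follows from the monotonicity of $N$.

For $y\ge0$ use $e^{-y}N[f](y)\le\mathbb E\,e^{-y-S}f(y+S)$. The integral of the right side against $(1+y)\,dy$ over $[0,\infty)$ is at most $C\,\mathbb E(1+|S|)^3$. For $y\le0$ use
$$\sum_if(y+\xi_i)\le(1+|y|)e^yY$$
and (2.2). The corresponding integral is at most
$$\mathbb E\,Y\int_0^\infty(1+t)^2\min\big(1,(1+t)e^{-t}Y\big)\,dt\le C\,\mathbb E\,Y(1+\ln_+Y)^3<\infty.$$

Write $L=L_n$. By maximality, $u_n(x)>f(x-L-1)$ for some $x\in[0,L+1)$. By (1.1), (2.4) and $r_n\ge0$,
$$e^{-L-1}(2+L-x)\le w_n(x)\le C\int(y-x)_+s_n^1(y)\,dy\le C(2+L-x)\int(1+|y-L|)s_n^1(y)\,dy.$$
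So the last integral is at least $ce^{-L}$. By the majorant, half of this amount comes from a bounded range of $y-L$. ∎

Summing (2.4) over the first $n$ steps and using Lemma 2.5, we get
$$ce^{-L_n}\le\frac1n+2\varepsilon.\tag{2.6}$$
Thus $L_n\to\infty$ as $n\to\infty$ and $\varepsilon\to0$.

We measure the mass well behind the front by
$$B_n=\int_0^{L_n/2}x^2\big(\tfrac12L_n-x\big)^2w_n(x)\,dx.$$

**2.7 Lemma.** If $\varepsilon$ is small enough and $L_n$ is large enough, then $\varepsilon L_n^2\le C$ and $B_{n+1}\ge(1-CL_n^{-2})B_n$.

*Proof.* Let $L=L_n$ and $\lambda=L/2$. Put $\chi(x)=x^2(\lambda-x)^2/\lambda^4$ on $[0,\lambda]$ and $\chi=0$ elsewhere. Then $\chi'$ is continuous, $|\chi''|\le2\lambda^{-2}$, and
$$|\chi'|\le2\sqrt\chi/\lambda\le\tfrac12\chi+2\lambda^{-2}.$$
Also, $\chi''\ge\lambda^{-2}$ at the points of $(0,\lambda)$ within $\lambda/12$ of an endpoint. By Taylor's formula,
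$$\mathbb E\chi(y-S)-\chi(y)=\frac{\sigma^2}2\int k(t)\chi''(y-t)\,dt.$$
Let $y\in[0,\lambda]$. If $y$ is within $\lambda/24$ of an endpoint, the right side is at least $c\lambda^{-2}$, since $k$ charges both half-lines and $\lambda$ is large. Otherwise $\chi(y)\ge c$, and the right side is at least $-\sigma^2\lambda^{-2}$. In both cases
$$\mathbb E\chi(y-S)\ge(1-C\lambda^{-2})\chi(y)+c\lambda^{-2}.$$
By the bounds on $\chi'$ and $\chi''$, an additional shift by $\varepsilon$ costs at most $\frac\varepsilon2\chi(y)+C\varepsilon\lambda^{-2}$.

For $x\in[0,\lambda]$ we have $\sum_iu_n(x+\varepsilon+\xi_i)\le e^{-L/3}Y$. Put $\zeta=\min(1,e^{-L/3}Y)$. By (2.1) and (2.2),
$$\int w_{n+1}\chi\ge e^\varepsilon\int w_n(y)\,\mathbb E\Big[(1-\zeta)\sum_ie^{\xi_i}\chi(y-\varepsilon-\xi_i)\Big]dy.$$
The expectation is nonnegative for all $y$. It is also at least $\mathbb E\chi(y-\varepsilon-S)-\mathbb EY\zeta$, and $\mathbb EY\zeta=O(L^{-3})$ by (2). For small $\varepsilon$ and large $L$, the term $c\lambda^{-2}$ absorbs both additive errors. Hence
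$$\int w_{n+1}\chi\ge\Big(1+\frac\varepsilon4-\frac C{L^2}\Big)\int w_n\chi.$$
The first claim follows from $w_{n+1}\le w_n$. The second follows because the weight in $B_n$ increases with $L_n$. ∎

**2.8 Lemma.** If $L=L_n$ is large enough, then $M_n\le C\big(L^{-4}B_n+Le^{-L}\big)$.

*Proof.* Let $v$ correspond to $w_n$ as in (1.1). Let $\psi$ solve $\frac{\sigma^2}2\psi''=-s_n^1$ on $[0,L]$ with zero boundary values. The Green function of this interval is at most $L-y$, so $0\le\psi\le Ce^{-L}$ by Lemma 2.5.

By (2.4), $v+\psi$ is concave and nonnegative on $[0,L]$. On $[L/8,3L/8]$ it is therefore at least one eighth of its maximum. Since $w_n\le Cv$,
$$M_n\le CL\max_{[0,L]}v+e^{-L}\le C\int_{L/8}^{3L/8}v+CLe^{-L}.$$
The last integral is at most
$$\int_{L/16}^{7L/16}w_n+M_n\int_{|t|>L/16}k\le CL^{-4}B_n+o(1)M_n.$$
Absorb the last term on the left. ∎

**2.9 Theorem.** There is $\varepsilon_*>0$ such that the following holds for $\varepsilon\le\varepsilon_*$. If $L_n$ is large enough, then $M_n\ge cL_n^2e^{-L_n}$. Moreover, for every $K$ there is $C_K$ such that $L_n\ge C_K$ implies $n\ge KL_n^2$ and
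$$L_n-L_m\le C_K\qquad\text{for }n-KL_n^2\le m\le n.$$

*Proof.* Put $\rho_n=L_n^6e^{-L_n}/B_n$. Since $B_n\le L_n^4M_n$, we have $\rho_n\ge c$. Suppose that $L_n\ge L_*$, a large constant, and let $n'=n+\lceil L_n^2\rceil$. By Lemma 2.7, $B_m\ge cB_n$ for $n\le m\le n'$.

Sum (2.4) from $n$ to $n'-1$. Lemmas 2.5, 2.7 and 2.8 give
$$cL_n^2e^{-L_{n'}}\le\big(1+2\varepsilon(n'-n)\big)M_n\le C\big(L_n^{-4}B_n+L_ne^{-L_n}\big).$$
If $L_{n'}\le2L_n$, this yields $\rho_{n'}\le C(1+\rho_n/L_n)$. If $L_{n'}>2L_n$, then $\rho_{n'}\le Ce^{-L_n}\rho_n$ directly. For large $L_*$, both cases give
$$\rho_{n'}\le C+\rho_n/2.$$

By (2.6), choose $n_0$ and $\varepsilon_*$ so that $L_{n_0}\ge L_*$ for all $\varepsilon\le\varepsilon_*$. Comparison with $\varepsilon=0$ shows that $L_{n_0}$ and $\rho_{n_0}$ are bounded uniformly in $\varepsilon$. Hence $\rho$ is bounded along the sequence $n_{i+1}=(n_i)'$. For $n_i\le m\le n_{i+1}$ we have $\rho_m\le C\rho_{n_i}$. So $c\le\rho_m\le C$ for all $m\ge n_0$, which gives the lower bound on $M_n$.

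These bounds and $B_{n_{i+1}}\ge cB_{n_i}$ imply $L_{n_{i+1}}\le L_{n_i}+C$. Let $n_i\le n<n_{i+1}$ with $L_n$ large; then $i$ is large. With $l=\lceil2K\rceil$ we get $L_{n_{i-l}}\ge L_n-C(l+1)$ and $n-n_{i-l}\ge lL_{n_{i-l}}^2\ge KL_n^2$. ∎

The majorant at the barrier is $g_0(x)=\mathbf 1_{x<0}\,\mathbb E(2+x+S)_+$. By (2), $\int(1+|x|)g_0(x)\,dx<\infty$.

**2.10 Lemma.** Let $\varepsilon\le\varepsilon_*$, and let $L=L_n$ be large enough. For every interval $J$, finite or not,
$$\int_Jr_n\le Ce^{-L}\min\Big(1,\frac{1+|J|}L\Big).$$
Moreover, $\int|\Delta w_n|\le Ce^{-L}$, $\ w_n(x)\le C(1+x)e^{-L}$ for $x\ge0$, and $s_n^0\le Ce^{-L}g_0$.

*Proof.* By (2.2), $d_{m+1}(x)\le e^\varepsilon Pd_m(x+\varepsilon)$. Iterate this $i$ times, where $l\le i<2l$ and $l=\lceil L^2\rceil$. The factor $e^{\varepsilon i}$ is bounded. By the Berry–Esseen theorem, a sum of $i$ copies of $S$ lies in a given translate of $-J$ with probability at most $C(1+|J|)/L$. Hence
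$$\int_Jd_n\le C\min\Big(1,\frac{1+|J|}L\Big)\int d_{n-i}.$$
Average over $i$. The sum of the integrals $\int d_{n-i}$ is at most $M_{n-2l}$, and $M_{n-2l}\le CL^2e^{-L}$ by Theorem 2.9.

The other term of $r_n$ has total mass $(e^\varepsilon-1)M_n\le Ce^{-L}$. Its mass in $J$ is at most
$$C\varepsilon(1+|J|)\sup w_n\le Ce^{-L}(1+|J|)/L.$$
This proves the first claim.

Since $\int\Delta w_n=0$, we have $\int s_n=\int r_n$, which bounds $\int|\Delta w_n|$. Lemma 1.4 then bounds $w_n$, and the bound on $s_n^0$ follows. ∎

## 3 Shape of the front

From now on, limits are taken along an arbitrary sequence of pairs $(n,\varepsilon)$ with $n\to\infty$, $n$ finite, and $\varepsilon\to0$. We write $L=L_n$.

Let $\varphi(x)=\sin\omega(x+a)$ and $\tilde\varphi(x)=\cos\omega(x+a)$, where $\omega\to0$ and $\varepsilon=O(\omega^2)$. By (2),
$$\mathbb E\cos\omega(S+\varepsilon)=1-\tfrac12\sigma^2\omega^2+o(\omega^3),\qquad\mathbb E\sin\omega(S+\varepsilon)=O(\omega^3).$$
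Therefore (2.3) gives
$$\int w_{m+1}\varphi=\Big(1+\varepsilon-\frac{\sigma^2\omega^2}2+o(\omega^3)\Big)\int w_m\varphi+O(\omega^3)\int w_m\tilde\varphi-\int s_m\varphi.\tag{3.1}$$

**3.2 Lemma.** Along a subsequence, $e^Lw_n(Lt)/L\to\frac\alpha\pi\sin\pi t$ weakly in $L^2(0,1)$, for some $\alpha\in(0,\infty)$.

*Proof.* Fix $K$ and an integer $p\ge1$. Let $n_1=n-\lfloor KL^2\rfloor$, and for $n_1\le m\le n$ put
$$\gamma_p(m)=e^LL^{-2}\int w_m(x)\sin\frac{p\pi x}L\,dx.$$
By Theorem 2.9, $L_m=L+O(1)$, so $\gamma_p(m)=O(1)$. The sine is at most $\frac{p\pi}L\min(|x|,|x-L|)$ in absolute value. By the majorants $g$ and $g_0$, the last term in (3.1) is $O(e^{-L}/L)$. Thus
$$\gamma_p(m+1)=\big(1+\varepsilon-p^2A/L^2\big)\gamma_p(m)+O(L^{-3}),$$
and consequently
$$\gamma_p(n)=e^{K(\varepsilon L^2-p^2A)}\gamma_p(n_1)+o(1).$$
On $[0,\pi]$ we have $|\sin p\theta|\le p\sin\theta$, and $\int_L^\infty w_m\le e^{-L}$. So $|\gamma_p(n_1)|\le p\gamma_1(n_1)+o(1)$, whence
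$$|\gamma_p(n)|\le p\,e^{-K(p^2-1)A}\gamma_1(n)+o(1).$$
As $K$ is arbitrary, $\gamma_p(n)\to0$ for $p\ge2$.

The functions $e^Lw_n(Lt)/L$ are uniformly bounded on $(0,1)$, so every weak limit is a multiple of $\sin\pi t$. The multiple is positive by the lower bound on $M_n$. ∎

Along this subsequence, Theorem 1.6 applies to $w=e^Lw_n$. Indeed, (1.7) holds with $\eta(R)=\int_{-\infty}^{-R}g$, by Lemmas 2.5 and 2.10. Put $x_n=L-\ln\alpha$.

**3.3 Lemma.** Along the same subsequence, $u_n(x_n+y)\to W(y)$ for every $y$.

*Proof.* By Helly's theorem we may assume that $u_n(x_n+\cdot)$ converges to a right-continuous function $u_*$ at its continuity points. By Theorem 1.6(b), $u_*(y)\sim|y|e^y$ as $y\to-\infty$.

By Lemma 2.10, the integral of $u_n-u_{n+1}$ over $x_n+J$ tends to zero for every bounded interval $J$. Pass to the limit in (2.1), using (2.2) and the majorant $f$. We get $u_*=F[u_*]$ a.e., and hence everywhere by right continuity.

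The rest is the classical product argument (see [BK2]). Iteration gives
$$1-u_*(y)=\mathbb E\prod_{|z|=i}\big(1-u_*(y+V(z))\big).$$
Since $\sum_{|z|=i}e^{V(z)}\to0$, the rightmost position tends to $-\infty$. So minus the logarithm of the product is
$$(1+o(1))\,e^y\sum_{|z|=i}\big(-y-V(z)\big)e^{V(z)},$$
which tends to $e^yD$ almost surely. Thus $u_*=W$, and $W$ is continuous. ∎

**3.4 Lemma.** Along the same subsequence,
$$e^{x_n}s_n^0(x)\to\mathbf 1_{x<0}\,Ph(x),\qquad e^{x_n}s_n^1(x_n+y)\to e^{-y}N[W](y)$$
in $L^1$ with the weight $1+|\cdot|$. Both limits have positive mass. In particular, $\kappa_0$ and $\kappa_1$ are well defined.

*Proof.* Convergence almost everywhere follows from Theorem 1.6(a) and Lemma 3.3, with the bounds $w_n(x)\le C(1+x)e^{-L}$ and $u_n\le f(\cdot-L)$ dominating inside the expectations. Multiples of $g_0$ and of a translate of $g$ dominate the two sequences. The first limit has positive mass because $\mathbb P(S>0)>0$. The second has positive mass by Lemma 2.5. ∎

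We now choose a normalization that does not depend on the subsequence. For large $L_n$, define $\ell_n\ge2$ by
$$M_n=\frac2{\pi^2}\,\ell_n^2\,e^{\kappa-\ell_n}.\tag{3.5}$$
Put $\varphi_n(x)=\sin\big(\pi(x+\kappa_0)/\ell_n\big)$.

**3.6 Theorem.** As $n\to\infty$ and $\varepsilon\to0$, assertions (a), (b) and (c) of Theorem 3 hold with $\ell_n$ in place of $\Phi$. Moreover:

(d) $e^{\ell_n-\kappa}w_n(\ell_nt)/\ell_n\to\frac1\pi\sin\pi t$ weakly in $L^2(0,1)$;

(e) $\ell_n=L_n+O(1)$ and $0\le\ell_{n+1}-\ell_n=O(\ell_n^{-2})$;

(f) $\int s_n\varphi_n=o(e^{-\ell_n}/\ell_n)$.

*Proof.* Claim (e) follows from $M_n\asymp L^2e^{-L}$ and $0\le M_n-M_{n+1}=\int d_n\le Ce^{-L}$.

For the other claims it suffices to work along the subsequence of Lemma 3.2. There $M_n\sim\frac{2\alpha}{\pi^2}L^2e^{-L}$, so $\ell_n=x_n+\kappa+o(1)$. This gives (b), (c) and (d). It also gives (a) at the continuity points of $h$.

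To prove (f), note that
$$\ell_n\varphi_n(x)\to\pi(x+\kappa_0),\qquad\ell_n\varphi_n(x_n+y)\to-\pi(y-\kappa_1).$$
The left sides are dominated by $C(1+|x|)$ and $C(1+|y|)$. By Lemma 3.4 and the definition of the barycenters, $\ell_ne^{x_n}\int s_n\varphi_n\to0$.

It remains to prove (a) at the jumps of $h$, which include $x=0$. The upper bound follows from the monotonicity of $u_n$ and the right continuity of $h$.

Let $\underline h(x)$ be the lower limit of $e^{\ell_n-\kappa}w_n(x)$ as $n\to\infty$ and $\varepsilon\to0$. The atoms of $U_-$ are at most $1$, so $\underline h(x)\ge h(x-)\ge h(x)-m_-$. For $x\ge0$,
$$w_{n+1}(x)\ge Pw_n(x)-e^{-L}g(x-L).$$
Here $g(-\infty)=0$, because $g$ is integrable and $e^yg(y)$ is nondecreasing. By Fatou's lemma and (e), $\underline h\ge P\underline h$ on $[0,\infty)$.

Thus $h-\underline h$ is bounded above, vanishes on $(-\infty,0)$, and satisfies $h-\underline h\le P(h-\underline h)$ on $[0,\infty)$. The walk enters $(-\infty,0)$ almost surely, so $h-\underline h\le0$. ∎

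## 4 Motion of the front

It remains to show that $\ell_n-\Phi(n,\varepsilon)\to0$. Put $\Psi(t)=t-\frac32\ln t$.

**4.1 Lemma.** There are numbers $y_n=y_n(\varepsilon)$ such that, as $n\to\infty$ and $\varepsilon\to0$,
$$y_n=\Psi(\ell_n)+o(1),\qquad y_{n+1}-y_n=\frac A{\ell_n^2}-\varepsilon+o(\ell_n^{-3}).$$

*Proof.* Write $\ell=\ell_n$ and $Z_n=\int w_n\varphi_n$. In the integrals below, the range $x>\ell$ is negligible because $w_n(x)\le e^{-x}$. By Theorem 3.6(d),
$$Z_n\sim\frac{\ell^2}{2\pi}e^{\kappa-\ell},\qquad\int w_n(x)\cos\frac{\pi(x+\kappa_0)}\ell\,dx=o(Z_n).$$
Now (3.1) and Theorem 3.6(f) give
$$\int w_{n+1}\varphi_n=Z_n\Big(1+\varepsilon-\frac A{\ell^2}+o(\ell^{-3})\Big).$$

Next we change the test function. Its derivative in $\ell$ is
$$-\frac{\pi(x+\kappa_0)}{\ell^2}\cos\frac{\pi(x+\kappa_0)}\ell.$$
Also, $\int_0^1t\sin\pi t\cos\pi t\,dt=-\frac1{4\pi}$. By the mean value theorem and Theorem 3.6(d), (e),
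$$\int w_{n+1}(\varphi_{n+1}-\varphi_n)=(\ell_{n+1}-\ell_n)\frac\ell{4\pi}e^{\kappa-\ell}(1+o(1))=Z_n\Big(\frac12\ln\frac{\ell_{n+1}}{\ell_n}+o(\ell^{-3})\Big).$$
Add the two identities and take logarithms. Both claims then hold for
$$y_n=-\ln\big(2\pi e^{-\kappa}Z_n\big)+\tfrac12\ln\ell_n.\qquad∎$$

**4.2 Lemma.** Put $\Phi_n=\Phi(n,\varepsilon)$. Then $\Phi_n^3\le Cn$. As $n\to\infty$ and $\varepsilon\to0$, we have $\Phi_n\to\infty$ and
$$\Psi(\Phi_{n+1})-\Psi(\Phi_n)=\frac A{\Phi_n^2}-\varepsilon+O(\Phi_n^{-4}).$$

*Proof.* The definition gives $\Lambda\le(3At)^{1/3}$ and $\Lambda\to\infty$, and $0\le G\le\frac34$. Let $\theta=\varepsilon\Lambda^2/A$, and let a dot denote $d/dt$. Then
$$\dot\Lambda=\frac A{\Lambda^2}-\varepsilon=\frac{A(1-\theta)}{\Lambda^2},\qquad\dot\theta=\frac{2A\theta(1-\theta)}{\Lambda^3}.$$
The function $G$ satisfies $\theta(1-\theta)G'(\theta)=\frac34(1-\theta)-G(\theta)$. Hence
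$$\dot\Phi=\dot\Lambda+\frac32\frac{\dot\Lambda}\Lambda-\frac{2AG(\theta)}{\Lambda^3}.$$
It follows that
$$\frac d{dt}\Psi(\Phi)=\frac A{\Lambda^2}-\varepsilon-\frac{2AG(\theta)}{\Lambda^3}+O(\Lambda^{-4})=\frac A{\Phi^2}-\varepsilon+O(\Phi^{-4}).$$
Integrate over $[n,n+1]$, using $\dot\Phi=O(\Phi^{-2})$. ∎

*Proof of Theorem 3.* Put $\Theta_n=y_n-\Psi(\Phi_n)$ and $\mu_n=\min(\ell_n,\Phi_n)$. By Lemmas 4.1 and 4.2,
$$\Theta_{n+1}-\Theta_n=A\big(\ell_n^{-2}-\Phi_n^{-2}\big)+o(\mu_n^{-3}).$$
Fix $\eta\in(0,1)$. Choose $n_1$ and $\varepsilon_1$ so that, for $n\ge n_1$ and $\varepsilon\le\varepsilon_1$,
$$\mu_n\ge3,\qquad|y_n-\Psi(\ell_n)|\le\eta,\qquad|\Theta_{n+1}-\Theta_n|\le\eta,$$
and the remainder above is at most $\frac14A\eta\mu_n^{-3}$ in absolute value. On $[3,\infty)$ we have $\frac12\le\Psi'<1$.

Suppose that $|\Theta_n|\ge2\eta$. Then $\ell_n-\Phi_n$ has the sign of $\Theta_n$, and its absolute value is at least $\eta$. So $|\ell_n^{-2}-\Phi_n^{-2}|\ge\frac34\eta\mu_n^{-3}$, and
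$$|\Theta_{n+1}|\le|\Theta_n|-\tfrac12A\eta\mu_n^{-3}\le|\Theta_n|-c\eta/n.$$
The value $\Theta_{n_1}$ is bounded uniformly in $\varepsilon\le\varepsilon_1$, since $\ell_{n_1}$ is largest at $\varepsilon=0$. The harmonic series diverges, so $\Theta_n$ enters $[-2\eta,2\eta]$ before a time $n_2$ that does not depend on $\varepsilon$. After that it stays in $[-3\eta,3\eta]$.

Therefore $|\ell_n-\Phi_n|\le8\eta$ for all $n\ge n_2$ and $\varepsilon\le\varepsilon_1$. Together with Theorem 3.6, this proves Theorem 3 for finite $n$.

The estimates are uniform in $n$, so we may let $n\to\infty$ at fixed $\varepsilon>0$. For (c) we also use the monotonicity of $u_n$ and the continuity of $W$. This gives the case $n=\infty$. ∎

*Proof of Theorem 1.* Apply Theorem 3(a) with $n=\infty$, where $\Phi=\sqrt{A/\varepsilon}=\pi\sigma/\sqrt{2\varepsilon}$. ∎

*Proof of Theorem 2.* Apply Theorem 3(a) and (c) with $\varepsilon=0$, where $\Phi=(3An)^{1/3}+\frac34$, and note that $\mathbb P(\mathcal L_n\le x)=u_n^0(x)$. ∎
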